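\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\d}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\EE}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathscr L}
\newcommand{\PP}{\mathscr P}
\newcommand{\CC}{\mathscr C}
\newcommand{\D}{\mathscr D}
\newcommand{\m}{\mathbf m}

\title{The dynamical stochastic heat flow and its Dirichlet form}
\author{Claude}
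\date{Autonomous unpublished manuscript}
\subjclass[2020]{60J46, 60H15, 82B44}
\keywords{Critical 2d stochastic heat flow, directed polymers, Dirichlet forms, Mosco convergence, noise sensitivity, black noise}

\begin{document}

\begin{abstract}
The critical $2d$ stochastic heat flow is the scaling limit of directed polymers and of the mollified stochastic heat equation in two space dimensions. These models are noise sensitive: a polymer of length $N$ begins to decorrelate when a fraction of order $1/\log N$ of its disorder is refreshed. The disorder itself does not survive the limit, which raises the question of what becomes of the refreshing dynamics. We prove that it has a unique scaling limit, and that this limit is a reversible diffusion on the space of flows. Its Dirichlet form is a logarithmically renormalized Efron--Stein sum, defined in terms of the flow alone.

Convergence holds for the stochastic heat equation under Ornstein--Uhlenbeck dynamics, locally uniformly in all three time parameters, and for lattice polymers under independent resampling. Away from the constants, the generator has purely absolutely continuous spectrum. This gives the sharp scale of noise sensitivity for all functionals of the flow.

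We also show that flows with different coupling parameters, built from the same disorder, are measurable functions of each other on every time interval. In particular, all critical $2d$ stochastic heat flows generate the same black noise.
\end{abstract}

\maketitle

\section{Motivation}

\subsection{A model case with finitely many variables}\label{SS:model}
Consider independent random variables $\zeta_1,\dots,\zeta_k$, and write $E_i$ for the operator that integrates out $\zeta_i$. If each variable is resampled at rate $1/L$, one obtains a reversible Markov process with Dirichlet form
\begin{equation}\label{e:ES}
\frac1L\sum_i\|F-E_iF\|_2^2=\frac1L\langle F,\NN F\rangle,\qquad \NN=\sum_i(1-E_i).
\end{equation}
Its semigroup is diagonal in the orthogonal Hoeffding decomposition:
\begin{equation}\label{e:hoeffding}
F_A=\prod_{i\in A}(1-E_i)\prod_{i\notin A}E_i\,F,\qquad e^{-\tau\NN/L}F=\sum_Ae^{-\tau|A|/L}F_A.
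\end{equation}
Suppose that the $\zeta_i$ are centered. A partition function with coupling $\sigma$ has the form $Z_\sigma=\sum_Ac(A)\prod_{i\in A}\sigma\zeta_i$, and therefore
\begin{equation}\label{e:toy}
e^{-\tau\NN/L}Z_\sigma=Z_{\sigma e^{-\tau/L}}.
\end{equation}
In words, the best prediction of a future partition function is the present one at a weaker coupling.

In a scaling limit, the variables $\zeta_i$ are lost and only the partition functions at one value of the coupling are retained. By \eqref{e:toy}, these can evolve autonomously only if they determine the partition functions at all weaker couplings. We show that this happens for the critical $2d$ stochastic heat flow, and we identify the resulting dynamics.

\subsection{The stochastic heat equation in an evolving environment}\label{SS:SHE}
Let $\xi$ be a space-time white noise on $\R\times\R^2$, let $\chi\in C_c^\infty(\R^2)$ be a probability density, and set $\chi_\e=\e^{-2}\chi(\cdot/\e)$. For $\theta\in\R$ and small $\e>0$, consider the It\^o equation
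\begin{equation}\label{e:SHE}
\partial_tZ=\tfrac12\Delta Z+\sqrt{\kappa_\e(\theta)}\,(\chi_\e*\xi)\,Z,\qquad
\kappa_\e(\theta)=\frac{4\pi}{L_\e}\Bigl(1+\frac{\theta+c_\chi}{L_\e}\Bigr),\qquad L_\e=\log\e^{-2},
\end{equation}
where $c_\chi$ is the explicit constant that makes $\theta$ agree with the parameter of \cite{Tsai}. We regard the fundamental solution $Z^{\e,\theta}_{s,t}(\d x,\d y)$ as a random element of the Polish space
\[
\Omega=C\bigl(\{(s,t)\in\R^2:s\le t\};\mathcal M\bigr).
\]
Here $\mathcal M$ is the space of locally finite non-negative measures on $\R^2\times\R^2$ with the vague topology, and $\Omega$ carries the topology of locally uniform convergence. As $\e\to0$, the law of $Z^{\e,\theta}$ converges to a measure $\mu^\theta$, the law of the \emph{critical $2d$ stochastic heat flow} \cite{CSZ,Tsai}.

We now let the environment evolve in an additional time variable $\tau\ge0$, as the stationary solution of
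\begin{equation}\label{e:OU}
\d\xi(\tau)=-L_\e^{-1}\xi(\tau)\,\d\tau+\sqrt{2/L_\e}\;\d B(\tau),
\end{equation}
with $B$ a cylindrical Wiener process on $L^2(\R\times\R^2)$. Write $Z^{\e,\theta}(\tau)$ for the flow built from $\xi(\tau)$. Gu and Tsai \cite[Section 1.3]{GT} found that the rate $1/L_\e$ is critical: on this scale, the correlation between linear functionals of $Z^{\e,\theta}(0)$ and $Z^{\e,\theta}(\tau)$ has a non-trivial limit.

The problem we address is whether the whole process $(Z^{\e,\theta}(\tau))_{\tau\ge0}$ converges, and whether its limit is a Markov process. One cannot define the limit by running \eqref{e:OU} on a noise that drives the flow. Indeed, the flow is a black noise, and it becomes independent of $\xi$ as $\e\to0$ \cite{GT,CD}.

\subsection{Definition of the pre-Dirichlet form}\label{SS:form}
We apply \eqref{e:ES} to the only independent variables left in the limit, namely the pieces of the flow on disjoint time intervals. Fix $\theta$, abbreviate $\mu=\mu^\theta$, and let $Z$ be the coordinate variable on $\Omega$. An \emph{observable on $[s,t]$} is a function
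\[
X=Z_{s,t}(\phi,\psi)=\int\phi(x)\psi(y)\,Z_{s,t}(\d x,\d y),\qquad s<t,\quad\phi,\psi\in C_c(\R^2).
\]
We call it \emph{dyadic} if $s,t$ are dyadic rationals, and write $X(Z')$ for its value at another flow $Z'$. Let $\F_{s,t}=\F_{[s,t]}$ be the $\mu$-completed $\sigma$-field generated by the observables on subintervals of $[s,t]$.

For $n\ge1$, let $\I_n$ be the set of intervals $[k2^{-n},(k+1)2^{-n}]$, $k\in\Z$, which we call \emph{blocks}. The $\sigma$-fields $(\F_I)_{I\in\I_n}$ are independent and generate the Borel $\sigma$-field of $\Omega$ up to null sets. Let $E_I$ integrate out $\F_I$, and set
\begin{equation}\label{e:En}
\NN_n=\sum_{I\in\I_n}(1-E_I),\qquad \ell_n=n\log2,\qquad
\EE_n(F,G)=\frac1{\ell_n}\sum_{I\in\I_n}\langle F-E_IF,G-E_IG\rangle_{L^2(\mu)}.
\end{equation}
Thus $\EE_n$, on its maximal domain, describes the resampling of blocks of length $\delta=2^{-n}$ at rate $1/\log(1/\delta)$. The decomposition \eqref{e:hoeffding} applies, with $A$ ranging over the finite subsets of $\I_n$.

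Let $\PP$ be the linear span of all products $X_1\cdots X_k$, $k\ge0$, of dyadic observables on intervals with disjoint interiors. Our pre-Dirichlet form is
\begin{equation}\label{e:E}
\EE(F,G)=\lim_{n\to\infty}\EE_n(F,G),\qquad F,G\in\PP.
\end{equation}

\section{Results and discussion}

\subsection{Existence of an associated diffusion}
The existence of the limit \eqref{e:E} rests on a description of the Hoeffding decomposition of an observable. The weights $\|X_A\|_2^2$ are those of the set of blocks visited by a Gamma subordinator. In time $u$, this subordinator visits about $u\ell_n$ blocks, which explains the normalization in \eqref{e:En}. It remains to pass from observables to arbitrary functionals. For this we show that $\PP$ is dense in $L^2(\mu)$, although its generators contain only one factor for each time interval.

\begin{main}[Existence]\label{thmI}
The limit \eqref{e:E} exists, and $(\EE,\PP)$ is densely defined and closable on $L^2(\mu)$. Its closure is the Mosco limit of the forms $\EE_n$ and is a conservative, local and quasi-regular Dirichlet form. In particular, it is associated to a $\mu$-reversible diffusion on $\Omega$.
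\end{main}

We call this diffusion the \emph{dynamical stochastic heat flow}. We denote its semigroup by $(T_\tau)$, its generator by $\LL$, and its stationary version by $(Z(\tau))_{\tau\ge0}$. As usual in this theory, the diffusion is determined only outside a set of initial states of capacity zero. All our convergence results concern stationary dynamics.

\subsection{Convergence of the stochastic heat equation and of directed polymers}
On $\PP$, two-time correlations factorize into second moments of single observables. By density, second moments therefore identify the weak limit of the approximating semigroups. Since this weak limit is itself a semigroup, the convergence is strong, and all multi-time distributions converge. Theorem \ref{thm:abstract} formulates this as a model-independent criterion. Together with a tightness estimate, it yields our main result.

\begin{main}[Convergence of the stochastic heat equation]\label{thmII}
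The processes $(Z^{\e,\theta}(\tau))_{\tau\ge0}$ have continuous versions, and these converge in law on $C([0,\infty);\Omega)$ to $(Z(\tau))_{\tau\ge0}$ as $\e\to0$.
\end{main}

The same limit arises from non-Gaussian disorder and jump dynamics. Let $(\omega(k,z))_{k\in\Z,z\in\Z^2}$ be i.i.d.\ with mean zero and variance one, and let $\lambda(\beta)=\log\E e^{\beta\omega}$ be finite near $\beta=0$. Let $S$ be the simple random walk on $\Z^2$ and $R_N=\sum_{k=1}^NP(S_{2k}=S_0)$. With $\gamma$ the Euler--Mascheroni constant, we say that $\beta_N\downarrow0$ lies in the \emph{window $\theta$} if
\begin{equation}\label{e:window}
\sigma_N^2:=e^{\lambda(2\beta_N)-2\lambda(\beta_N)}-1=\frac1{R_N}\Bigl(1+\frac{\theta+\gamma+o(1)}{\log N}\Bigr).
\end{equation}
Let $[\,\cdot\,]$ round to an even integer, or to a site of $\Z^2$ with even coordinate sum. The rescaled partition functions, normalized as in \cite[Section 1.1]{KPZ}, are
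\[
Z^N_{s,t}(\d x,\d y)=\frac N4\,E\Bigl[e^{\sum_{[Ns]<k<[Nt]}(\beta_N\omega(k,S_k)-\lambda(\beta_N))}\mathbf 1_{\{S_{[Nt]}=[\sqrt{N/2}\,y]\}}\Bigm|S_{[Ns]}=[\sqrt{N/2}\,x]\Bigr]\d x\,\d y.
\]
We resample each $\omega(k,z)$ independently at rate $1/\log N$ and obtain a stationary process $Z^N(\tau)$.

\begin{main}[Convergence of directed polymers]\label{thmIII}
Assume \eqref{e:window}. For any observables $X_1,\dots,X_k$, the process $(X_i(Z^N(\tau)))_{i\le k}$ converges in law to $(X_i(Z(\tau)))_{i\le k}$ in the Skorokhod space $D([0,\infty);\R^k)$.
\end{main}

\subsection{Dependence on the coupling parameter and identification of the generator}
As Subsection \ref{SS:model} suggests, the Markov property comes with a statement about the static flow.

\begin{main}[One flow determines all others]\label{thmIV}
There are $\Omega$-valued random variables $(Z^{\theta'})_{\theta'\in\R}$ on $(\Omega,\mu)$, with $Z^\theta=Z$, that have the following properties.
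\begin{enumerate}[(i)]
\item For any $\theta_1,\dots,\theta_k$, the solutions $(Z^{\e,\theta_i})_{i\le k}$ driven by the same noise converge in law to $(Z^{\theta_i})_{i\le k}$. The same holds, for finite families of observables, for polymers in the same environment and in distinct windows $\theta_i$.
\item For all $\theta'$ and $s<t$, the restriction of $Z^{\theta'}$ to subintervals of $[s,t]$ generates $\F_{s,t}$.
\item For every dyadic observable $X$,
\begin{equation}\label{e:explicit}
X(Z^{\theta'})=\lim_{n\to\infty}\sum_{A\subset\I_n}\exp\Bigl(\frac{(\theta'-\theta)|A|}{2\ell_n}\Bigr)X_A\qquad\text{in }L^2(\mu).
\end{equation}
\item The generator is essentially self-adjoint on $\PP$. For $F\in\PP$,
\begin{equation}\label{e:generator}
T_\tau F=F(Z^{\theta-2\tau}),\qquad \LL F=-2\,\frac{\d}{\d\theta'}\Big|_{\theta'=\theta}F(Z^{\theta'}).
\end{equation}
\end{enumerate}
\end{main}

By (i), the flow $Z^{\theta'}$ has law $\mu^{\theta'}$, and the law of $(Z,Z^{\theta'})$ is invariant under time shifts. Hence $Z\mapsto Z^{\theta'}$ commutes with these shifts, and by (ii) it is an isomorphism of noises in the sense of Tsirelson \cite{Tsirelson}. A diffusive rescaling of the flow only shifts $\theta$ \cite{CSZ,Tsai}. It follows that the black noise of the stochastic heat flow is invariant under rescaling of time, up to isomorphism, although the flow is not.

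\subsection{Spectrum and noise sensitivity}
Under \eqref{e:OU}, the $k$-th Wiener chaos is an eigenspace with eigenvalue $k/L_\e$. In the limit, these eigenvalues merge into a continuum.

\begin{main}[Spectrum and sharp noise sensitivity]\label{thmV}
\leavevmode
\begin{enumerate}[(i)]
\item On the orthogonal complement of the constants, $-\LL$ has purely absolutely continuous spectrum, equal to $[0,\infty)$. In particular, the dynamics is mixing and has no spectral gap. For $X=Z_{0,1}(\phi,\psi)$,
\[
\lim_{\tau\to\infty}\tau\operatorname{Cov}\bigl(X(Z(0)),X(Z(\tau))\bigr)=4\pi\int_0^1\!\int_{\R^2}(p_a\phi)^2(p_{1-a}\psi)^2\,\d z\,\d a,
\]
where $p_t=e^{t\Delta/2}$.
\item If $\tau_\e\to\tau\in[0,\infty]$, then $(Z^{\e,\theta}(0),Z^{\e,\theta}(\tau_\e))$ converges in law to $(Z(0),Z(\tau))$, where $Z(\infty)$ is an independent copy of $Z(0)$. The same holds for finite families of observables of the polymer.
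\end{enumerate}
\end{main}

Thus the whole flow is stable below the critical scale and completely renewed above it. At the critical scale, (i) shows that every non-constant $F\in L^2(\mu)$ has a correlation strictly between $0$ and $1$.

\subsection{Earlier work on the flow and on related dynamics}
The second moment in the critical window was computed by Bertini and Cancrini \cite{BC}, and all higher moments by Gu, Quastel and Tsai \cite{GQT}. Caravenna, Sun and Zygouras \cite{CSZ} constructed the flow as a limit of polymers. Its composition law is due to Clark and Mian \cite{CM} and to Tsai \cite{Tsai}, who also characterized the flow axiomatically and proved the convergence of \eqref{e:SHE}. Further static universality results are in \cite{DHP}.

Closest to the present paper are \cite{GT} and \cite{CD}. Gu and Tsai prove the black noise property and compute the limiting two-time correlation of an observable, using the Gaussian version of \eqref{e:toy}. Caravenna and Donadini prove asymptotic independence for polymers when a fixed fraction of the disorder is resampled. To our knowledge, even the uniqueness of the limiting two-time law at the critical scale has remained open. A coupling of all parameters $\theta$ was constructed by Clark and Tsai \cite{CT} through conditional Gaussian multiplicative chaos. That coupling is a martingale in $\theta$ and uses fresh randomness to increase $\theta$. The coupling in Theorem \ref{thmIV} uses none.

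Among other black noises, Markovian dynamics were constructed for critical planar percolation by Garban, Pete and Schramm \cite{GPS}, and for the Brownian web by Howitt and Warren \cite{HW}. For the directed landscape, Bhatia \cite{Bhatia} recently obtained non-trivial subsequential limits of dynamical Brownian last passage percolation.

\section{Construction of the semigroup}\label{S:semigroup}

\subsection{Known facts and result of this section}
We write $p_t$ also for the heat kernel, and set
\[
j^\theta(r)=\int_0^\infty\frac{e^{\theta u}r^{u-1}}{\Gamma(u)}\,\d u,
\]
which is integrable on bounded subintervals of $(0,\infty)$. We use the following known properties of the flow.

\begin{enumerate}[(F1)]
\item \emph{Composition} (\cite[Section 2.2]{Tsai}, \cite[Sections 1.2 and 2.2]{GT}). For $t_0<\dots<t_k$, the $\sigma$-fields $\F_{t_{i-1},t_i}$ are independent and generate $\F_{t_0,t_k}$. Moreover, in $L^2(\mu)$,
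\begin{equation}\label{e:CK}
Z_{t_0,t_k}(\phi,\psi)=\lim_{r\to0}\int\phi(x_1)\psi(y_k)\prod_{i=1}^{k-1}\chi_r(y_i-x_{i+1})\prod_{i=1}^kZ_{t_{i-1},t_i}(\d x_i,\d y_i).
\end{equation}
\item \emph{Second moments} (\cite{BC,Tsai}, \cite[Section 2.2]{GT}). The mean of $Z_{s,s+t}(\d x,\d y)$ is $p_t(y-x)\,\d x\,\d y$. Its covariance has the density
\[
K_t(x,x';y,y')=4\pi\!\!\iint\limits_{0<a<b<t}\!\!j^\theta(b-a)\iint p_a(z-x)p_a(z-x')\,p_{\frac{b-a}2}(w-z)\,p_{t-b}(y-w)p_{t-b}(y'-w)\,\d z\,\d w\,\d a\,\d b,
\]
which is the kernel of a bounded operator on $L^2(\R^4)$.
\item \emph{Influence of a block} (\cite[Lemma 3.1]{Tsai}, in the form used in \cite[Section 2.3.1]{GT}). For an observable $X$ on $[s,t]$, there is $C<\infty$ such that $\|X-E_IX\|_4^4\le C|I|^{5/4}$ for all blocks $I\subset[s,t]$. In the notation of these papers, $X-E_IX=(Z\bullet W_I\bullet Z)(\phi\otimes\psi)$, and any exponent below $3/2$ is admissible.
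\item \emph{Static convergence} (\cite[Proposition 1.5]{Tsai}, \cite[Theorem 1.6]{GQT}). For every $\theta$, the law of $Z^{\e,\theta}$ on $\Omega$ converges to $\mu^\theta$, and all moments of each observable converge.
\end{enumerate}

For two observables $X=Z_{s,t}(\phi,\psi)$ and $X'=Z_{s,t}(\phi',\psi')$ on the same interval, (F2) reads
\begin{equation}\label{e:q}
q^\theta(X,X'):=\int XX'\,\d\mu^\theta=\mu(X)\mu(X')+\iint_{s<a<b<t}H(a,b)\,j^\theta(b-a)\,\d a\,\d b,
\end{equation}
where
\[
H(a,b)=4\pi\bigl\langle(p_{a-s}\phi)(p_{a-s}\phi'),\ p_{(b-a)/2}[(p_{t-b}\psi)(p_{t-b}\psi')]\bigr\rangle_{L^2(\R^2)}.
\]
The function $H$ is continuous on $\{s\le a\le b\le t\}$. Neither $H$ nor the means depend on $\theta$.

\begin{theorem}\label{thm:semigroup}
For each $\tau\ge0$, the operators $e^{-\tau\NN_n/\ell_n}$ converge strongly on $L^2(\mu)$. The limits $T_\tau$ form a strongly continuous symmetric Markov semigroup with $T_\tau1=1$ and the following properties.
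\begin{enumerate}[(i)]
\item For dyadic $s<t$, $T_\tau$ maps $L^2(\F_{s,t})$ into itself. If $F_i\in L^2(\F_{s_i,t_i})$ for intervals with dyadic endpoints and disjoint interiors, then $T_\tau(F_1\cdots F_k)=\prod_iT_\tau F_i$.
\item For dyadic observables on the same interval, $\langle X,T_\tau X'\rangle=q^{\theta-\tau}(X,X')$.
\item For $F\in\PP$ and $z\in\R$, the sequence $e^{z\NN_n/\ell_n}F$ converges in $L^2(\mu)$. The space $\PP$ lies in the domain of the generator, and on $\PP$ the Dirichlet form of $(T_\tau)$ is given by \eqref{e:E}.
\item Theorem \ref{thmV}\,(i) holds for this semigroup.
\end{enumerate}
\end{theorem}

From now on, $\LL$ and $(\EE,\D(\EE))$ denote the generator and the Dirichlet form of this semigroup. We show in Section \ref{S:core} that $(\EE,\D(\EE))$ is the closure of \eqref{e:E}.

\subsection{Hoeffding components and the Gamma subordinator}
Let $Y$ be the driftless subordinator with L\'evy measure $e^{-r}\d r/r$, and denote its law by $P$. Since $Y_u$ has density $r^{u-1}e^{-r}/\Gamma(u)$, we have
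\begin{equation}\label{e:potential}
\int_0^\infty e^{\theta u}P(Y_u\in\d r)\,\d u=e^{-r}j^\theta(r)\,\d r.
\end{equation}
This renewal interpretation of $j^\theta$ goes back to \cite{Dickman}, where the closely related Dickman subordinator is used.

Fix dyadic $s<t$, and consider only $n$ with $s,t\in2^{-n}\Z$. On triples $(a,u,Y)$ with $a\in(s,t)$ and $u>0$, define the measure
\[
\m=\mathbf 1_{\{a+Y_u<t\}}\,e^{\theta u+Y_u}\,\d a\,\d u\,P(\d Y).
\]
It is finite by \eqref{e:potential}. Let $\mathsf A_n\subset\I_n$ be the set of blocks visited by $(a+Y_v)_{0\le v\le u}$, and let $\nu_n=|\mathsf A_n|$. The closed range of $Y$ is a Lebesgue null set. Hence, for almost every $(a,Y)$, the closed range of $a+Y$ contains no dyadic point, and the path changes blocks only by jumps.

\begin{lemma}\label{lem:spectral}
For observables $X,X'$ on $[s,t]$ and non-empty $A\subset\I_n$,
\begin{equation}\label{e:spectral}
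\langle X_A,X'_A\rangle=\int\mathbf 1_{\{\mathsf A_n=A\}}\,H(a,a+Y_u)\,\d\m.
\end{equation}
\end{lemma}

\begin{proof}
Both sides vanish unless $A=\{I_1<\dots<I_k\}$ consists of blocks in $[s,t]$. Apply \eqref{e:CK} to the partition of $[s,t]$ into blocks. For fixed $r$, the $A$-component of the integral is obtained by replacing $Z_I$ with its centered version if $I\in A$, and with its mean otherwise.

By independence and (F2), the inner product of two such components is a composition of operators on $L^2(\R^4)$, tested against $\phi\otimes\phi'$ and $\psi\otimes\psi'$. A block in $A$ contributes $K_{2^{-n}}$, any other block contributes $p_{2^{-n}}^{\otimes2}$, and between consecutive blocks there is a convolution with $\chi_r^{\otimes2}$. Fubini's theorem applies because all these kernels are non-negative and define bounded operators. As $r\to0$, the convolutions tend strongly to the identity and may be dropped.

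We now integrate out the space variables, using the semigroup property and $p_r(x)^2=(4\pi r)^{-1}p_{r/2}(x)$. The result is
\begin{equation}\label{e:blocks}
\langle X_A,X'_A\rangle=\int_{a_i<b_i\in I_i}H(a_1,b_k)\prod_{i=1}^kj^\theta(b_i-a_i)\prod_{i=2}^k\frac1{a_i-b_{i-1}}\prod_{i=1}^k\d a_i\,\d b_i.
\end{equation}

On the other hand, $\mathsf A_n=A$ means that there are jump times $u_1<\dots<u_{k-1}$ in $(0,u)$, necessarily unique, such that $a_i:=a+Y_{u_{i-1}}$ and $b_i:=a+Y_{u_i-}$ lie in $I_i$ for all $i$. Here $u_0=0$ and $u_k=u$. We sum over these jumps by the multivariate Mecke formula \cite[Theorem 4.4]{LP}. Each selected jump contributes the density $e^{-(a_i-b_{i-1})}/(a_i-b_{i-1})$. The $k$ pieces between them are independent copies of $Y$. Integrating over their durations gives the densities $e^{-(b_i-a_i)}j^\theta(b_i-a_i)$, by \eqref{e:potential}. The exponential factors multiply to $e^{-(b_k-a_1)}$, which cancels the weight $e^{Y_u}$ in $\m$. So the right-hand side of \eqref{e:spectral} also equals \eqref{e:blocks}.
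\end{proof}

\begin{lemma}\label{lem:count}
We have $\nu_n/\ell_n\to u$ in $\m$-measure, and $\sup_n\int e^{c\nu_n/\ell_n}\,\d\m<\infty$ for every $c>0$.
\end{lemma}

\begin{proof}
Put $\delta=2^{-n}$. Let $J_n$ be the number of jumps of $Y$ up to time $u$ that are larger than $\delta$, and let $\Sigma_n$ be the sum of the remaining jumps up to that time. The variable $J_n$ is Poisson with mean $u(\ell_n+O(1))$, so $J_n/\ell_n\to u$ in probability for fixed $u$.

The non-negative integer $\nu_n-1-J_n$ counts the small jumps of $a+Y$ that straddle a point of $\delta\Z$. A jump of size $r\le\delta$ does so for a fraction $r/\delta$ of the values $a\in(s,t)$. Thus
\[
E\int_s^t(\nu_n-1-J_n)\,\d a=(t-s)\,E\Sigma_n/\delta\le(t-s)u.
\]
This proves convergence in $\d a\otimes P$-measure for each $u$. Since $\m$ is finite and absolutely continuous with respect to $\d a\,\d u\,P$, the first claim follows.

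Between two large jumps, a piece of the path with displacement $r$ meets at most $2+r/\delta$ blocks. Hence
\[
\nu_n\le2(J_n+1)+\Sigma_n/\delta\le2+2\sum_{v\le u}\min\{1,\Delta Y_v/\delta\}.
\]
Set $f(r)=2c\ell_n^{-1}\min\{1,r/\delta\}$, which is bounded uniformly in $n$. Since $\int_0^\infty\min\{1,r/\delta\}e^{-r}\d r/r\le\ell_n+2$, we have $\int_0^\infty(e^{f(r)}-1)e^{-r}\d r/r\le C_c$ for all $n$. For $M>0$, the exponential formula for Poisson processes and the inequality $e^{f-Mr}-1\le(e^f-1)+(e^{-Mr}-1)$ give
\[
E\,e^{c\nu_n/\ell_n-MY_u}\le e^{2c/\log2}\exp\bigl(u(C_c-\log(1+M))\bigr).
\]
On $\{Y_u<t-s\}$ we have $e^{Y_u}\le e^{(1+M)(t-s)}e^{-MY_u}$. Choosing $M$ with $\log(1+M)>C_c+\theta$ and integrating over $a$ and $u$ proves the second claim.
\end{proof}

\subsection{Density of multilinear functionals}
Let $\PP_n\subset\PP$ be the span of the products $\prod_{I\in A}Z_I(\phi_I,\psi_I)$ with $A\subset\I_n$ finite. Let $\PP_n[s,t]$ be defined in the same way, using only blocks in $[s,t]$. The next proof adapts the Taylor expansion of \cite[Section 2.3.1]{GT}.

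\begin{lemma}\label{lem:density}
For dyadic $s<t$ and $F\in L^2(\F_{s,t})$, the distance from $F$ to $\PP_n[s,t]$ tends to zero as $n\to\infty$. Consequently, the distance from any $F\in L^2(\mu)$ to $\PP_n$ tends to zero.
\end{lemma}

\begin{proof}
By density, we may assume $F=h(\mathbf X)$, where $h\in C_c^\infty(\R^k)$ and $\mathbf X=(X_1,\dots,X_k)$ consists of dyadic observables on subintervals of $[s,t]$, with non-negative test functions. Take $n$ so large that all endpoints lie in $2^{-n}\Z$.

First, each $X_i$ lies in the closure of $\PP_n[s,t]$. Indeed, by \eqref{e:CK} it is an $L^2$-limit of integrals of non-negative continuous functions against a product $\bigotimes_IZ_I$. By dominated convergence, these functions may be cut off to have compact support. They can then be approximated uniformly by sums of tensor products supported in a fixed compact set. This gives convergence in $L^2$, because the $Z_I$ are independent and have square integrable mass on compact sets.

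By (F1), $L^2(\F_{s,t})$ is the tensor product of the spaces $L^2(\F_I)$ over the blocks $I\subset[s,t]$. Let $\Lambda_I\subset L^2(\F_I)$ be the closed span of $1$ and the observables on $I$. Let $\pi_I$ act on the $I$-th factor as the orthogonal projection onto $\Lambda_I$, and as the identity on the other factors. The $\pi_I$ commute, and their product is the projection onto $\overline{\PP_n[s,t]}$. Therefore
\begin{equation}\label{e:union}
\operatorname{dist}(F,\PP_n[s,t])^2\le\sum_{I\subset[s,t]}\|F-\pi_IF\|_2^2.
\end{equation}

Fix $I$ and write $U=E_I\mathbf X$ and $V=\mathbf X-U$. The range of $\pi_I$ contains the $X_i$ and all square integrable functions of the other blocks. It is also stable under multiplication by bounded functions of the other blocks. Hence it contains $h(U)+\nabla h(U)\cdot V$. By Taylor's formula and (F3),
\[
\|F-\pi_IF\|_2^2\le\|h(U+V)-h(U)-\nabla h(U)\cdot V\|_2^2\le C\int|V|^4\,\d\mu\le C'2^{-5n/4}.
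\]
There are $(t-s)2^n$ blocks, so \eqref{e:union} tends to zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:semigroup}}
\emph{Step 1. (Convergence on $\PP$)} Let $X$ be a dyadic observable, $z\in\R$ and $m\ge n$. For $A\subset\I_m$, the component $X_A$ is an eigenvector of $\NN_m$ with eigenvalue $|A|$. It is also an eigenvector of $\NN_n$, whose eigenvalue is the number of blocks of $\I_n$ that contain a member of $A$. Lemma \ref{lem:spectral} therefore gives
\[
\bigl\|(e^{z\NN_n/\ell_n}-e^{z\NN_m/\ell_m})X\bigr\|_2^2=\int\bigl(e^{z\nu_n/\ell_n}-e^{z\nu_m/\ell_m}\bigr)^2H(a,a+Y_u)\,\d\m.
\]
By Lemma \ref{lem:count} and Vitali's theorem, this tends to zero as $n,m\to\infty$. In the same way, using \eqref{e:potential} with $\theta+z$ in place of $\theta$,
\begin{equation}\label{e:laplace}
\langle X,e^{z\NN_n/\ell_n}X'\rangle\to\mu(X)\mu(X')+\int e^{zu}H(a,a+Y_u)\,\d\m=q^{\theta+z}(X,X').
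\end{equation}
For $F_i$ as in (i) and large $n$, we have $e^{z\NN_n/\ell_n}(F_1\cdots F_k)=\prod_ie^{z\NN_n/\ell_n}F_i$, and the $i$-th factor lies in $L^2(\F_{s_i,t_i})$. Since the factors are independent, $e^{z\NN_n/\ell_n}F$ converges in $L^2(\mu)$ for every $F\in\PP$.

\emph{Step 2. (The semigroup)} The operators $e^{-\tau\NN_n/\ell_n}$ are contractions, so by Lemma \ref{lem:density} they converge strongly on all of $L^2(\mu)$. The semigroup law, symmetry, positivity, the preservation of constants and (i) pass to the limit, and (ii) is \eqref{e:laplace}. For a product $F=X_1\cdots X_k$ as in the definition of $\PP$, we obtain
\begin{equation}\label{e:product}
\langle F,T_\tau F\rangle=\prod_iq^{\theta-\tau}(X_i,X_i).
\end{equation}
This tends to $\|F\|_2^2$ as $\tau\to0$. Since $\|F-T_\tau F\|_2^2\le2\langle F,F-T_\tau F\rangle$, strong continuity follows by density.

\emph{Step 3. (The form)} Let $F\in\PP$. The spectral measures of $\NN_n/\ell_n$ with respect to $F$ converge weakly to that of $-\LL$, because their Laplace transforms converge. By Step 1, they have bounded exponential moments. Hence $F\in\D(\LL)$ and $\EE_n(F,F)\to\EE(F,F)$. Polarization gives (iii).

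\emph{Step 4. (The spectrum)} By (ii) and the uniqueness of Laplace transforms, the spectral measure of a dyadic observable $X$ is
\[
\mu(X)^2\delta_0+\rho_X(u)\,\d u,\qquad\rho_X(u)=\frac{e^{\theta u}}{\Gamma(u)}\iint_{s<a<b<t}H(a,b)(b-a)^{u-1}\,\d a\,\d b.
\]
By \eqref{e:product}, the spectral measure of a product $F$ is a convolution of such measures. It is thus the sum of $\mu(F)^2\delta_0$ and an absolutely continuous measure. So $F-\mu(F)$ belongs to the absolutely continuous subspace. This subspace is closed and linear, and by Lemma \ref{lem:density} it is the orthogonal complement of the constants. In particular,
\begin{equation}\label{e:mixing}
T_\tau F\to T_\infty F:=\mu(F)\qquad\text{as }\tau\to\infty,\text{ for all }F\in L^2(\mu).
\end{equation}
If $\phi,\psi\ge0$ are non-zero, then $\rho_X>0$ on $(0,\infty)$, so the spectrum is $[0,\infty)$. Finally, on each interval $[0,R]$ the measures $r^{u-1}\d r/\Gamma(u)$ converge weakly to $\delta_0$ as $u\to0$. Therefore
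\[
\lim_{\tau\to\infty}\tau\int_0^\infty e^{-\tau u}\rho_X(u)\,\d u=\rho_X(0+)=\int_s^tH(a,a)\,\d a,
\]
which is the claimed asymptotics of the covariance. \qed

\section{Mosco convergence from two-time second moments}\label{S:abstract}

\subsection{Setup and result}
\begin{assumption}\label{ass}
For each $\e$, let $(\xi(\tau))_{\tau\ge0}$ be a stationary reversible Markov process with invariant law $\P_\e$ and strongly continuous semigroup $(T^\e_\tau)$ on $L^2(\P_\e)$. Let $(Z^\e_{s,t})_{s<t}$ be $\mathcal M$-valued measurable functions of its state, and write $Z^\e(\tau)=Z^\e(\xi(\tau))$. As $\e\to0$, we assume the following.
\begin{enumerate}[(1)]
\item Each finite family of observables of $Z^\e$ converges in law, and in second moments, to the same family under $\mu$.
\item For $\tau>0$ and dyadic $t_0<\dots<t_k$, the pairs $(Z^\e_{t_{i-1},t_i}(0),Z^\e_{t_{i-1},t_i}(\tau))$, $1\le i\le k$, are independent.
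\item For $\tau>0$ and dyadic observables $X,X'$ on the same interval,
\[
\E\bigl[X(Z^\e(0))\,X'(Z^\e(\tau))\bigr]\to q^{\theta-\tau}(X,X').
\]
\end{enumerate}
\end{assumption}

Let $\CC$ be the algebra of bounded continuous functions of finitely many observables. It is dense in $L^2(\mu)$, and $\|G(Z^\e)\|_2\to\|G\|_2$ for $G\in\CC$. Following \cite{KS}, we say that $F_\e\in L^2(\P_\e)$ converges \emph{strongly} to $F\in L^2(\mu)$ if
\begin{equation}\label{e:strong}
\|F_\e-G(Z^\e)\|_2\to\|F-G\|_2\qquad\text{for all }G\in\CC.
\end{equation}
By the triangle inequality, this is equivalent to the existence of $G_k\in\CC$ with $G_k\to F$ in $L^2(\mu)$ and $\lim_k\limsup_\e\|F_\e-G_k(Z^\e)\|_2=0$. The latter description shows that strong convergence is preserved under linear combinations and under multiplication by $G(Z^\e)$ for $G\in\CC$. It also shows that inner products of strongly convergent families converge.

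\begin{theorem}\label{thm:abstract}
Let Assumption \ref{ass} hold.
\begin{enumerate}[(i)]
\item If $F_\e\to F$ strongly and $\tau_\e\to\tau\in[0,\infty]$, then $T^\e_{\tau_\e}F_\e\to T_\tau F$ strongly. In particular, the Dirichlet forms of $(T^\e_\tau)$ converge to $\EE$ in the sense of Mosco.
\item For $\tau_0<\dots<\tau_k$ and $G_0,\dots,G_k\in\CC$,
\[
\E\prod_{i=0}^kG_i(Z^\e(\tau_i))\to\int G_0\,T_{\tau_1-\tau_0}\bigl(G_1\cdots T_{\tau_k-\tau_{k-1}}G_k\bigr)\,\d\mu.
\]
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:abstract}}
\emph{Step 1. (Weak convergence)} Let $F$ be one of the products spanning $\PP_n$. By (1) and (2), $F(Z^\e)$ converges in law and in second moment, so its square is uniformly integrable as $\e\to0$. Truncation then shows that $F(Z^\e)\to F$ strongly. By linearity, this holds for all $F\in\PP_n$.

Write two such products as $F=\prod_IF^I$ and $G=\prod_IG^I$, where $F^I$ and $G^I$ are observables on $I$ or equal to $1$. For $\tau>0$, Assumption \ref{ass} and Theorem \ref{thm:semigroup}\,(i)--(ii) yield
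\[
\langle F(Z^\e),T^\e_\tau G(Z^\e)\rangle=\prod_I\E\bigl[F^I(Z^\e(0))\,G^I(Z^\e(\tau))\bigr]\to\prod_I\langle F^I,T_\tau G^I\rangle=\langle F,T_\tau G\rangle.
\]
By Lemma \ref{lem:density}, any two elements of $L^2(\mu)$ can be approximated from the same space $\PP_n$. Since all the semigroups are contractive, it follows that
\begin{equation}\label{e:weak}
\langle F_\e,T^\e_\tau G_\e\rangle\to\langle F,T_\tau G\rangle\qquad\text{whenever $F_\e\to F$ and $G_\e\to G$ strongly.}
\end{equation}

\emph{Step 2. (Strong convergence)} We now use that both $(T^\e_\tau)$ and $(T_\tau)$ are symmetric semigroups. By \eqref{e:weak} at time $2\tau$,
\[
\|T^\e_\tau F_\e\|_2^2=\langle F_\e,T^\e_{2\tau}F_\e\rangle\to\langle F,T_{2\tau}F\rangle=\|T_\tau F\|_2^2.
\]
Expanding the square in \eqref{e:strong} and using \eqref{e:weak} again, we find that $T^\e_\tau F_\e\to T_\tau F$ strongly.

\emph{Step 3. (Varying times)} For $\tau\in(0,\infty)$, we may replace $\tau$ by $\tau_\e$, because the spectral theorem gives
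\begin{equation}\label{e:lipschitz}
\|T^\e_\tau-T^\e_{\tau'}\|\le\frac{|\tau-\tau'|}{\min\{\tau,\tau'\}}.
\end{equation}
If $\tau=0$, then for each $\eta>0$ and small $\e$,
\[
\|T^\e_{\tau_\e}F_\e-F_\e\|_2\le\|T^\e_\eta F_\e-F_\e\|_2\to\|T_\eta F-F\|_2,
\]
and we let $\eta\to0$. If $\tau=\infty$, then similarly
\[
\|T^\e_{\tau_\e}F_\e-\E F_\e\|_2\le\|T^\e_\eta F_\e-\E F_\e\|_2\to\|T_\eta F-\mu(F)\|_2,
\]
and we let $\eta\to\infty$, using \eqref{e:mixing}. This proves (i); for the reformulation as Mosco convergence, see Appendix \ref{app}.

\emph{Step 4. (Several times)} The passage to (ii) is the usual iteration, carried out for instance in \cite[Section 8.4]{GOS}. By the Markov property of $\xi$, the left-hand side of (ii) is obtained from $G_k(Z^\e)$ by alternately applying $T^\e_{\tau_{i+1}-\tau_i}$ and multiplying by $G_i(Z^\e)$, and then integrating. Both operations preserve strong convergence. \qed

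\section{Tightness and convergence for the stochastic heat equation}\label{S:SHE}

\subsection{Result of this section}
Let $(T^\e_\tau)$ be the semigroup of \eqref{e:OU}. It multiplies the $k$-th Wiener chaos by $e^{-k\tau/L_\e}$. The $k$-th chaos of $X(Z^{\e,\theta})$ depends on $\theta$ only through the factor $\kappa_\e(\theta)^{k/2}$. As in \cite[Appendix A]{GT}, this gives, for every observable $X$ and $\theta'<\theta$,
\begin{equation}\label{e:shift}
T^\e_{\eta_\e(\theta,\theta')}X(Z^{\e,\theta})=X(Z^{\e,\theta'}),\qquad\eta_\e(\theta,\theta'):=\frac{L_\e}2\log\frac{\kappa_\e(\theta)}{\kappa_\e(\theta')}\to\frac{\theta-\theta'}2.
\end{equation}

Assumption \ref{ass} holds for $Z^\e=Z^{\e,\theta}$. Indeed, (1) is contained in (F4), and (2) holds because \eqref{e:OU} acts independently on disjoint time strips. For (3), take $\eta_\e=\eta_\e(\theta,\theta-\tau)$. By \eqref{e:shift} and (F4),
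\[
\langle X(Z^{\e,\theta}),T^\e_{2\eta_\e}X'(Z^{\e,\theta})\rangle=\E\bigl[X(Z^{\e,\theta-\tau})X'(Z^{\e,\theta-\tau})\bigr]\to q^{\theta-\tau}(X,X'),
\]
and \eqref{e:lipschitz} allows us to replace $2\eta_\e$ by its limit $\tau$. What remains to be proved is tightness.

\begin{proposition}\label{prop:tight}
The processes $(Z^{\e,\theta}(\tau))_{\tau\ge0}$ have continuous versions. As $\e\to0$, they converge in law on $C([0,\infty);\Omega)$ to a stationary Markov process $(Z(\tau))_{\tau\ge0}$ with marginal $\mu$ and semigroup $(T_\tau)$. For every observable $X$,
\begin{equation}\label{e:fourth}
\E|X(Z(\tau))-X(Z(0))|^4\le C_X\tau^2.
\end{equation}
\end{proposition}

We combine the forward-backward martingale decomposition of \cite{LZ} with the static regularity of the flow; see \cite[Sections 4--5]{GOS} for a tightness argument of this kind. The feature that we exploit here is \eqref{e:shift}: the flow at parameter $\theta$ is a smoothing of the flow at parameter $\theta+2$.

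\subsection{A maximal inequality for smoothed functionals}
\begin{lemma}\label{lem:maximal}
Let $p\in[2,\infty)$, $F\in L^p(\P_\e)$, $\eta>0$ and $G=T^\e_\eta F$. Then $\tau\mapsto G(\xi(\tau))$ has a continuous version, and
\[
\Bigl\|\sup_{\tau\le h}|G(\xi(\tau))-G(\xi(0))|\Bigr\|_p\le C_p\sqrt{h/\eta}\,\|F\|_p,
\]
with $C_p$ depending only on $p$.
\end{lemma}

\begin{proof}
Let $D$ denote the Malliavin derivative, and put $t=\eta/L_\e$. By Mehler's formula and Gaussian integration by parts,
\[
\langle DG(\xi),f\rangle=\frac{e^{-t}}{\sqrt{1-e^{-2t}}}\,\E'\bigl[F\bigl(e^{-t}\xi+\sqrt{1-e^{-2t}}\,\xi'\bigr)\,\xi'(f)\bigr],\qquad f\in L^2(\R\times\R^2),
\]
where $\E'$ averages over an independent white noise $\xi'$. Bessel's inequality gives the classical reverse Poincar\'e bound
\[
L_\e^{-1}|DG|^2\le\frac{T^\e_\eta(F^2)}{L_\e(e^{2t}-1)}\le\frac{T^\e_\eta(F^2)}{2\eta}.
\]
Since $T^\e_\eta$ is a contraction on $L^{p/2}$, the claim follows from \eqref{e:LZ}.
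\end{proof}

\subsection{Proof of Proposition \ref{prop:tight}}
Testing against a suitable countable family of products $\phi\otimes\psi$, with non-zero $\phi,\psi\ge0$, embeds $\mathcal M$ homeomorphically as a closed subset of $\R^{\mathbb N}$. It therefore suffices to fix one such pair and $R\in\mathbb N$, and to control the real field
\[
f_\e(\tau,s,t)=Z^{\e,\theta}_{s,t}(\tau)(\phi,\psi),\qquad\tau\in[0,R],\quad(s,t)\in\triangle:=\{-R\le s\le t\le R\}.
\]
We restrict at first to rational $\tau$. For a flow $Z'$, let $\varpi_r(Z')$ be the supremum of the increments of $(s,t)\mapsto Z'_{s,t}(\phi,\psi)$ between points of $\triangle$ at distance less than $r$. Put $Z^+=Z^{\e,\theta+2}$ and $\eta_\e=\eta_\e(\theta+2,\theta)$, so that $\eta_\e\to1$.

\emph{Step 1. (Static modulus)} Let $\G_{s,t}$ be generated by the white noise on $[s,t]\times\R^2$, and let $X^+=Z^+_{-R-1,R+1}(\phi,\psi)$. The chaos expansion shows that, for $(s,t)\in\triangle$,
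\[
\E[X^+|\G_{s,t}]=Z^+_{s,t}(p_{s+R+1}\phi,\,p_{R+1-t}\psi)\ge c\,Z^+_{s,t}(\phi,\psi),
\]
with $c>0$ depending only on $\phi,\psi,R$. By independence, the left-hand side equals $\E[\E[X^+|\G_{s,\infty}]\,|\,\G_{-\infty,t}]$. Applying Doob's inequality once in $t$ and once in $s$, we get
\[
\bigl\|\sup\nolimits_\triangle Z^+_{s,t}(\phi,\psi)\bigr\|_4\le C\|X^+\|_4.
\]
The right-hand side is finite for each $\e$, and bounded as $\e\to0$ by (F4). Hence $\|\varpi_r(Z^+)\|_2\to0$ as $r\to0$ for each $\e$. Since $\varpi_r$ is continuous on $\Omega$, (F4) and uniform integrability also give
\begin{equation}\label{e:static}
\lim_{r\to0}\lim_{\e\to0}\|\varpi_r(Z^+)\|_2=\lim_{r\to0}\|\varpi_r\|_{L^2(\mu^{\theta+2})}=0.
\end{equation}

\emph{Step 2. (Uniformity in $\tau$)} The modulus $\varpi_r$ is a countable supremum of absolute values of differences of observables. By \eqref{e:shift} and the positivity of the semigroup,
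\[
\varpi_r(Z^{\e,\theta})\le T^\e_{\eta_\e}[\varpi_r(Z^+)]\qquad\text{almost surely}.
\]
Lemma \ref{lem:maximal} with $p=2$ then implies
\begin{equation}\label{e:uniform}
\bigl\|\sup\nolimits_{\tau\le R}\varpi_r(Z^{\e,\theta}(\tau))\bigr\|_2\le C_R\|\varpi_r(Z^+)\|_2.
\end{equation}

\emph{Step 3. (Modulus in $\tau$)} For fixed $(s,t)$, Lemma \ref{lem:maximal} with $p=4$ and $F=Z^+_{s,t}(\phi,\psi)$ gives
\begin{equation}\label{e:tau}
\E\sup_{\tau\le h}|f_\e(\tau,s,t)-f_\e(0,s,t)|^4\le Ch^2.
\end{equation}
Cover $[0,R]$ by $O(1/h)$ intervals of length $h\le1$. By stationarity, the modulus of continuity of $f_\e(\cdot,s,t)$ at scale $h$ has $L^4$-norm at most $C_Rh^{1/4}$.

\emph{Step 4. (Conclusion)} Apply Step 3 at the points of a finite $r$-net of $\triangle$, and use \eqref{e:uniform} to compare other points with the net. For $h<r$, the modulus of continuity of $f_\e$ in all three variables at scale $h$ then has $L^2$-norm at most
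\[
3C_R\|\varpi_r(Z^+)\|_2+C_{R,r}h^{1/4}.
\]
For fixed $\e$, this shows that $f_\e$ is almost surely uniformly continuous. Its continuous extension to real $\tau$ is a version of the original field, by \eqref{e:tau}. The constants are uniform for small $\e$, so \eqref{e:static} gives tightness along every sequence $\e\to0$. Theorem \ref{thm:abstract}\,(ii) identifies the finite-dimensional distributions of every limit point. Finally, \eqref{e:fourth} follows from \eqref{e:tau}, Fatou's lemma and bilinearity in $(\phi,\psi)$. \qed

\section{Change of parameter and the associated diffusion}\label{S:core}
In this section we prove Theorem \ref{thmIV}, except for its assertion on polymers, and complete the proofs of Theorems \ref{thmI} and \ref{thmII}.

\subsection{The flows determine each other}
Let $\theta'<\theta$ and $\tau=(\theta-\theta')/2$. By \eqref{e:shift} and Theorem \ref{thm:abstract}\,(i), $X(Z^{\e,\theta'})\to T_\tau X$ strongly for every observable $X$. The pairs $(Z^{\e,\theta},Z^{\e,\theta'})$ are tight by (F4). If $(Z,Z')$ is a limit point, then Fatou's lemma and \eqref{e:strong} give
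\[
\E|X(Z')-G(Z)|^2\le\|T_\tau X-G\|_2^2,\qquad G\in\CC.
\]
Letting $G\to T_\tau X$, we obtain
\begin{equation}\label{e:graph}
X(Z')=(T_\tau X)(Z)\qquad\text{almost surely}.
\end{equation}
Countably many observables generate the Borel $\sigma$-field of $\Omega$. So $Z'$ is a measurable function $Z^{\theta'}$ of $Z$, and this function does not depend on the limit point.

Let $\F'_{s,t}$ be the completed $\sigma$-fields generated by $Z^{\theta'}$, and let $s<t$ be dyadic. By \eqref{e:graph} and Theorem \ref{thm:semigroup}\,(i), we have $\F'_{s,t}\subset\F_{s,t}$ and
\begin{equation}\label{e:TF}
T_\tau F=F(Z^{\theta'}),\qquad F\in\PP.
\end{equation}
With Lemma \ref{lem:density}, it follows that $T_\tau$ maps $L^2(\F_{s,t})$ into $L^2(\F'_{s,t})$. But $T_\tau=e^{\tau\LL}$ is self-adjoint and injective on the invariant subspace $L^2(\F_{s,t})$, so its range there is dense. Hence $\F'_{s,t}=\F_{s,t}$. By continuity of the flows, this extends to all real $s<t$.

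For $\theta'>\theta$, we exchange the roles of the two parameters. The pair again converges in law, and its two components generate the same $\sigma$-fields. So the second component is again a function $Z^{\theta'}$ of the first. Joint convergence for finitely many parameters follows, since in any limit point each component is the prescribed function of $Z$. This proves Theorem \ref{thmIV}\,(ii), and (i) for the stochastic heat equation.

\subsection{Identification of the generator}
The operators $\NN_n$, and hence the semigroup $(T_\tau)$, are defined through the $\sigma$-fields $\F_I$ alone. They therefore do not change if we start from $Z^{\theta'}$ instead of $Z$. Applying \eqref{e:TF} at an arbitrary parameter, and using the joint convergence just proved, we get
\begin{equation}\label{e:all}
T_\tau[F(Z^{\theta'})]=F(Z^{\theta'-2\tau}),\qquad F\in\PP,\quad\theta'\in\R,\quad\tau\ge0.
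\end{equation}
In particular, $F(Z^{\theta'})=T_{(\theta+2-\theta')/2}[F(Z^{\theta+2})]$ for $\theta'<\theta+2$. Differentiating at $\theta'=\theta$ gives \eqref{e:generator}.

For $\theta'\le\theta$, formula \eqref{e:explicit} follows from \eqref{e:graph} and the definition of $T_\tau$. For $\theta'=\theta+2z$ with $z>0$, let $\hat X=\lim_ne^{z\NN_n/\ell_n}X$, which exists by Theorem \ref{thm:semigroup}\,(iii). Then
\[
T_z\hat X=\lim_ne^{-z\NN_n/\ell_n}e^{z\NN_n/\ell_n}X=X=T_z[X(Z^{\theta'})].
\]
Since $T_z$ is injective, \eqref{e:explicit} holds in this case too.

Finally, $\PP^+=\{F(Z^{\theta+2}):F\in\PP\}$ is dense in $L^2(\mu)$, by Lemma \ref{lem:density} at parameter $\theta+2$ and Theorem \ref{thmIV}\,(ii). By \eqref{e:all},
\[
(1-\LL)\PP=(1-\LL)T_1\PP^+.
\]
The operator $(1-\LL)T_1$ is bounded, self-adjoint and injective, so the right-hand side is dense. Thus $\LL$ is essentially self-adjoint on $\PP$, which proves Theorem \ref{thmIV}\,(iv).

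An operator core is also a form core. Hence $(\EE,\D(\EE))$ is the closure of \eqref{e:E}. It is the Mosco limit of the $\EE_n$ because the semigroups converge strongly.

\subsection{Quasi-regularity and locality}
The form is conservative because $T_\tau1=1$. The core $\PP$ consists of continuous functions and contains a countable family that separates the points of $\Omega$. For quasi-regularity, it remains to find compact sets whose complements have small capacity. We obtain them from the continuous process of Proposition \ref{prop:tight}, in the spirit of \cite{LR}.

For an open set $U\subset\Omega$, let $\tau_U=\inf\{\tau\ge0:Z(\tau)\in U\}$, and define $e_U$ by $e_U(Z(0))=\E[e^{-\tau_U}|Z(0)]$. Then $0\le e_U\le1$, and $e_U=1$ almost everywhere on $U$. The Markov property at the fixed time $\tau$ gives $e^{-\tau}T_\tau e_U\le e_U$. Consequently,
\[
\frac1\tau\langle e_U-e^{-\tau}T_\tau e_U,e_U\rangle\le\frac1\tau\langle e_U-e^{-\tau}T_\tau e_U,1\rangle\le\E e^{-\tau_U}.
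\]
Letting $\tau\to0$ shows that $e_U\in\D(\EE)$ and $\operatorname{Cap}(U)\le\E e^{-\tau_U}$. Since $C([0,m];\Omega)$ is Polish, there are increasing compact sets $\Omega_m\subset\Omega$ such that $Z(\tau)\in\Omega_m$ for all $\tau\le m$ with probability at least $1-1/m$. Then
\[
\operatorname{Cap}(\Omega\setminus\Omega_m)\le e^{-m}+1/m\to0.
\]

For locality, let $F,G\in\D(\EE)$ have disjoint compact supports. By truncation, we may assume that $|F|,|G|\le1$. By compactness, there are observables $X_1,\dots,X_k$ and $c>0$ such that $\max_i|X_i(z)-X_i(z')|\ge c$ for all $z\in\operatorname{supp}F$ and $z'\in\operatorname{supp}G$. Since $FG=0$, \eqref{e:fourth} gives
\[
|\EE(F,G)|=\lim_{\tau\to0}\frac1\tau\bigl|\E[F(Z(0))G(Z(\tau))]\bigr|\le\limsup_{\tau\to0}\frac1{c^4\tau}\sum_i\E|X_i(Z(\tau))-X_i(Z(0))|^4=0.
\]

By Appendix \ref{app}, there is an associated diffusion, and Theorem \ref{thmI} is proved. Started from $\mu$, this diffusion has the same finite-dimensional distributions as the limit in Proposition \ref{prop:tight}. This proves Theorem \ref{thmII}.

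\section{Convergence for directed polymers}\label{S:polymer}

\subsection{Verification of the criterion}
The static input is \cite[Theorems 1.1 and 6.1]{CSZ}; see \cite[Section 1.1]{KPZ} for the normalization and the relation to the parameter of \cite{Tsai}. It states that, in the window $\theta$, every finite family of observables of $Z^N$ converges in law to the same family under $\mu^\theta$, with bounded fourth moments. This gives Assumption \ref{ass}\,(1). Part (2) holds because intervals with disjoint interiors use disjoint sets of sites.

For a site $x\in\Z\times\Z^2$, let $\zeta_x=(e^{\beta_N\omega(x)-\lambda(\beta_N)}-1)/\sigma_N$. These variables are independent, with mean zero and variance one. Expanding the Gibbs weight gives a finite sum
\[
X(Z^N)=\sum_Bc_N(B)\prod_{x\in B}\sigma_N\zeta_x
\]
over sets $B$ of sites, with coefficients that do not depend on $\beta_N$. For a second observable $X'$ on the same interval, with coefficients $c'_N$, put $Q_N(v)=\sum_Bc_N(B)c'_N(B)v^{|B|}$.

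Let $z_N\to z\in\R$. For large $N$, the number $\sigma_N^2e^{z_N/\log N}$ is the variance \eqref{e:window} of a sequence of inverse temperatures in the window $\theta+z$. The static result therefore implies
\begin{equation}\label{e:QN}
Q_N\bigl(\sigma_N^2e^{z_N/\log N}\bigr)\to q^{\theta+z}(X,X').
\end{equation}
By \eqref{e:toy}, we have $\E[X(Z^N(0))X'(Z^N(\tau))]=Q_N(\sigma_N^2e^{-\tau/\log N})$. So Assumption \ref{ass}\,(3) holds, and Theorem \ref{thm:abstract} applies.

We have now verified the criterion for both models. Theorem \ref{thmV}\,(ii) follows by applying Theorem \ref{thm:abstract}\,(i) to $G_1(Z^\e)$ and pairing the result with $G_0(Z^\e)$, for $G_0,G_1\in\CC$. For the stochastic heat equation, tightness of the pairs on $\Omega^2$ is provided by (F4).

\subsection{Tightness}
\begin{proof}[Proof of Theorem \ref{thmIII}]
The finite-dimensional distributions converge by Theorem \ref{thm:abstract}\,(ii). It suffices to show, for a single observable $X$, that the processes $X^N(\tau)=X(Z^N(\tau))$ are tight with continuous limit points.

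Let $\LL_N$ be the generator of the resampling dynamics. Since $x^2\le e^{2x}$ for $x\ge0$, \eqref{e:QN} with $X'=X$ gives
\[
\|\LL_NX(Z^N)\|_2^2=\sum_B\Bigl(\frac{|B|}{\log N}\Bigr)^2c_N(B)^2\sigma_N^{2|B|}\le Q_N\bigl(\sigma_N^2e^{2/\log N}\bigr)\le C.
\]
Consider Dynkin's decomposition $X^N(\tau)=X^N(0)+V^N(\tau)+M^N(\tau)$ into a drift and a martingale. By stationarity, the derivative of $V^N$ has bounded second moments, so $(V^N)$ is tight in $C([0,\infty))$. Moreover,
\begin{equation}\label{e:M}
\E|M^N(\tau)-M^N(\tau')|^2=2|\tau-\tau'|\,\langle X(Z^N),-\LL_NX(Z^N)\rangle\le C|\tau-\tau'|.
\end{equation}

Every subsequence has a further subsequence along which $V^N$ and the values of $X^N$ at rational times converge jointly in law. By Proposition \ref{prop:tight}, the limit of the latter extends to a continuous process. Hence $M^N$ converges at rational times to a continuous process, and by \eqref{e:M} all its finite-dimensional distributions converge. Aldous' theorem on martingales, recalled in Appendix \ref{app}, shows that $M^N$ converges in the Skorokhod space along this subsequence. Its limit is continuous, and the claim follows.
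\end{proof}

\subsection{Several temperatures in one environment}
It remains to prove Theorem \ref{thmIV}\,(i) for polymers. Let $\beta'_N$ lie in a window $\theta'<\theta$, with corresponding $\sigma'_N$, $\zeta'_x$ and $\widetilde Z^N$. Define $\tau_N$ by $\sigma'_N=\sigma_Ne^{-\tau_N/\log N}$, so that $\tau_N\to\tau=(\theta-\theta')/2$.

The map $\beta\mapsto(e^{\beta\omega-\lambda(\beta)}-1)/\beta$ extends smoothly to $\beta=0$ as an $L^2$-valued function, with value $\omega$ there. Both $\beta_N$ and $\beta'_N$ are asymptotic to $R_N^{-1/2}\sim\sqrt{\pi/\log N}$. Hence
\[
r_N:=\E[\zeta_x\zeta'_x]=1-\tfrac12\|\zeta_x-\zeta'_x\|_2^2=1-O(|\beta_N-\beta'_N|^2)=1-o(1/\log N).
\]
By \eqref{e:toy} and \eqref{e:QN}, again with $X'=X$,
\[
\bigl\|e^{\tau_N\LL_N}X(Z^N)-X(\widetilde Z^N)\bigr\|_2^2=2Q_N\bigl((\sigma'_N)^2\bigr)-2Q_N\bigl((\sigma'_N)^2r_N\bigr)\to0.
\]
So $X(\widetilde Z^N)$ converges strongly to $T_\tau X=X(Z^{\theta'})$. Finitely many strongly convergent families converge jointly in law, since they can be approximated by elements of $\CC$. Taking the largest of the $\theta_i$ as the reference parameter completes the proof. \qed

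\appendix

\section{Tools from the theory of Dirichlet forms and martingales}\label{app}

\subsection{Diffusions}
Let $(\EE,\D(\EE))$ be a conservative symmetric Dirichlet form on $L^2$ of a probability measure on a Polish space. The capacity of an open set $U$ is the infimum of $\EE(F,F)+\|F\|_2^2$ over all $F\in\D(\EE)$ with $F\ge1$ almost everywhere on $U$. The following three conditions together imply that the form is quasi-regular:
\begin{enumerate}[(i)]
\item there are increasing compact sets whose complements have capacity tending to zero;
\item continuous functions are dense in $\D(\EE)$;
\item countably many continuous functions in $\D(\EE)$ separate points.
\end{enumerate}
The form is local if $\EE(F,G)=0$ whenever $F$ and $G$ have disjoint compact supports. A local quasi-regular form is associated to a diffusion \cite[Theorems IV.3.5 and V.1.11]{MR}.

\subsection{Mosco convergence}
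Closed forms $\EE_n$ converge to $\EE$ in the sense of Mosco if $\EE(F,F)\le\liminf_n\EE_n(F_n,F_n)$ whenever $F_n\to F$ weakly, and if every $F$ is the strong limit of some $F_n$ with $\EE_n(F_n,F_n)\to\EE(F,F)$. Forms are set to $+\infty$ outside their domains. This convergence is equivalent to strong convergence of the semigroups. See \cite{Mosco} for a fixed Hilbert space and \cite{KS} for varying spaces as in \eqref{e:strong}.

\subsection{Forward and backward martingales}
Let $\xi$ solve \eqref{e:OU}, and let $G\in L^2$ have a square integrable Malliavin derivative. By \cite{LZ}, $G(\xi(\tau))$ has a continuous version, and on $[0,h]$
\[
G(\xi(\tau))-G(\xi(0))=\tfrac12M_\tau-\tfrac12\bigl(\overline M_h-\overline M_{h-\tau}\bigr).
\]
Here $M$ is a continuous martingale with $M_0=0$ and quadratic variation $2L_\e^{-1}\int_0^\tau|DG|^2(\xi(\tau'))\,\d\tau'$, and $\overline M$ is its counterpart for the time-reversed process. For $p\in[2,\infty)$, the Burkholder--Davis--Gundy inequality and stationarity give
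\begin{equation}\label{e:LZ}
\Bigl\|\sup_{\tau\le h}|G(\xi(\tau))-G(\xi(0))|\Bigr\|_p\le C_p\sqrt h\,\bigl\|L_\e^{-1}|DG|^2\bigr\|_{p/2}^{1/2}.
\end{equation}

\subsection{Convergence of martingales}
Suppose that real c\`adl\`ag martingales $M^N$ converge in finite-dimensional distributions to a continuous process, and that $(M^N(\tau))_N$ is uniformly integrable for each $\tau$. Then $M^N$ converges in law in the Skorokhod space \cite{Aldous}.

\end{document}
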